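\documentclass[12pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\FF{\mathbb{F}}
\newcommand\CP{\mathbb{CP}}
\newcommand\sS{\mathscr{S}}
\newcommand\Sh{\operatorname{Sh}}
\newcommand\Loc{\operatorname{Loc}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\sHom{\mathscr{H}\!om}
\newcommand\msh{\mu\mathrm{sh}}
\newcommand\msif{\operatorname{SS}^{\infty}}

\title{\textbf{Reeb chords in cosphere bundles\\ of highly connected manifolds}}
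\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Arnol'd's chord conjecture for closed Legendrians with vanishing Maslov class in $S^*M$, for every contact form, when $M$ is a closed $(r-1)$-connected manifold of dimension at most $3r-1$, with $r\geq2$. This includes all simply connected manifolds of dimension at most five. The result also holds for connected sums of such manifolds and for smooth projective complete intersections of complex dimension at least two.

Over any closed simply connected $M$, we show that a Maslov zero Legendrian without chords produces an infinite dimensional perfect module over $C_*(\Omega M;\FF_2)$ whose self-extension algebra is finite dimensional. For the manifolds above, such modules are excluded on $M$ or on a bundle over $M$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\alpha$ be a contact form on a closed manifold and let $T_t$ be its Reeb flow. A Legendrian submanifold $\Lambda$ has a \emph{Reeb chord} if $T_t(\Lambda)\cap\Lambda\neq\varnothing$ for some $t>0$. The chord conjecture, which goes back to Arnol'd \cite{Arnold}, predicts that every non-empty closed Legendrian has one. It was proved by Mohnke for boundaries of subcritical Stein domains \cite{Mohnke}, by Hutchings and Taubes in dimension three \cite{HT}, and by Z.~Zhou for boundaries of Liouville domains with vanishing symplectic cohomology \cite{ZZhou}. Shelukhin has recently proved it for a large class of contact manifolds that carry a periodic Reeb flow \cite{Shelukhin}.

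Cosphere bundles are a basic test case. The conjecture is known for conormal bundles \cite{BCS}, and for Legendrians with $\pi_2=0$ when the Hurewicz map $\pi_2(M)\to H_2(M)$ is non-zero \cite{ZZhou}. The latter paper also treats aspherical Legendrians in the presence of a semi-dilation. Guo and Zhou proved the conjecture for $S^*T^3$ \cite{GZ}. Bro\'ci\'c and Cant \cite{BC} obtained further cases from Viterbo restriction, among them all spin Legendrians when $w_2(M)$ does not vanish on $\pi_2(M)$.

In this paper we consider bases such as the K3 surface, the quintic threefold and the connected sums $\#_g(S^r\times S^r)$ with $g,r\geq2$, whose loop space homology grows exponentially. Our only assumption on $\Lambda$ is that its Maslov class vanishes. This holds, for instance, whenever $H^1(\Lambda;\ZZ)=0$. The Legendrian need not be orientable, spin or fillable, and it may be loose.

\begin{definition}
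A closed manifold $N$ of dimension at least two is of \emph{suspension type} if it is simply connected and the complement of a point in $N$ is homotopy equivalent to a suspension.
\end{definition}

\begin{theorem}\label{main}
Let $M$ be a closed connected manifold which is of suspension type or, more generally, admits a submersion $N\to M$ with $N$ of suspension type. Let $\alpha$ be any contact form defining the standard contact structure on $S^*M$. Then every non-empty closed Legendrian $\Lambda\subseteq S^*M$ with vanishing Maslov class has a Reeb chord for $\alpha$.
\end{theorem}

\begin{corollary}\label{examples}
The conclusion of Theorem \ref{main} holds for the following closed manifolds $M$.
\begin{enumerate}
\item All $(r-1)$-connected manifolds of dimension at most $3r-1$, where $r\geq2$. In particular, all $(r-1)$-connected manifolds of dimension $2r$ or $2r+1$.
\item All manifolds of dimension at most five with finite fundamental group.
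\item All connected sums of manifolds as in (1) and of products $S^a\times S^b$ with $a,b\geq2$.
\item All smooth complete intersections in complex projective space of complex dimension at least two.
\item All simply connected manifolds with $H_2(M;\ZZ)$ torsion free and $\dim M+b_2(M)\leq8$.
\end{enumerate}
\end{corollary}

Both statements are proved in Section \ref{final}. They follow from a geometric theorem, valid over every simply connected base, and an algebraic one. We use coefficients in $k=\FF_2$ and call a complex \emph{finite} if its total cohomology is finite dimensional.

\begin{theorem}\label{geometric}
Let $M$ be a closed simply connected real analytic manifold, and let $\Lambda\subseteq S^*M$ be a closed connected real analytic Legendrian with vanishing Maslov class. Assume that $\Lambda$ has no Reeb chord for some smooth contact form. Then:
\begin{enumerate}
\item There is a constructible sheaf $G$ on $M$ with finite stalks and $\msif(G)=\Lambda$.
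\item There is a compact object $X$ of the category $\Loc(M)$ of derived local systems such that $\End(X)$ is finite and the stalk of $X$ is not finite.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{algebraic}
Let $M$ be of suspension type. If $X\in\Loc(M)$ is compact and $\End(X)$ is finite, then the stalk of $X$ is finite.
\end{theorem}

The proofs occupy Sections \ref{quantization} and \ref{local}. Compact objects of $\Loc(M)$ are perfect modules over $C_*(\Omega M)$, and Theorem \ref{algebraic} is Koszul dual to a statement of the type conjectured by Auslander and Reiten \cite{AR}. Its counterpart in commutative algebra concerns rings whose maximal ideal has vanishing cube; see \cite{HSV}.

Here is an outline of the argument. The doubling construction gives a sheaf microsupported on $\Lambda$ and on a nearby Reeb translate of $\Lambda$. As there are no chords, the translate can be pushed along the flow for all time. We remove it using Kuo's description of microlocal projectors by wrapping \cite{Kuo}, and we measure the microstalk of the result by pairing it with a second double. This gives a sheaf whose stalks may be infinite but change only by finite amounts. Simple connectivity lets us subtract local systems until the stalks are finite. The outcome is $G$, and $X$ is the colimit of the sheaves $T_tG$.

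For Theorem \ref{algebraic}, we show that the stalk of a compact local system either has bounded Betti numbers or grows as fast as $H_*(\Omega M)$. In the first case it is eventually periodic, because $k$ is finite. In the second case the tensor product of $X$ with its dual grows too fast to have finite homology.

\begin{remark}
Doubling a Legendrian and moving one copy away is the method by which Guillermou quantizes closed exact Lagrangians \cite{Guillermou}. In his setting the flow is a translation and the second copy leaves every compact set. Here the orbit of the second copy may be dense and may accumulate on $\Lambda$, so neither the microstalks nor the stalks of the limit are evidently finite.

The work closest to ours in spirit is that of Hu, Shende and Wang \cite[Appendix B]{HSW}. They relate the chord conjecture to homological algebra, and deduce the existence of a chord from a cogeneration hypothesis arising from the partially wrapped Fukaya category. The algebraic condition in Theorem \ref{algebraic} involves the base $M$ alone, which is why it can be verified for all Legendrians at once.
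\end{remark}

\begin{remark}
We do not treat Legendrians with non-zero Maslov class, so Theorem \ref{main} is not the full chord conjecture for these cosphere bundles. Microstalks along such a Legendrian are periodic complexes, and the truncation argument of Subsection \ref{finitestalks} does not apply to them. Our proof also gives no bound on the length of the chord.
\end{remark}

\section{Microlocal sheaf theory}\label{prelim}

This section fixes notation and states the results that we quote.

\subsection{Conventions}

Throughout, $k=\FF_2$ and $M$ is a closed connected manifold of dimension $n$. We write $D(k)$ for the unbounded derived $\infty$-category of $k$, and $\Sh(M)$ for the $\infty$-category of sheaves with values in $D(k)$. All functors are derived. In particular $\Hom$ and $\End$ take values in $D(k)$.

For $F\in\Sh(M)$, let $\msif(F)\subseteq S^*M$ be the projectivized microsupport \cite{KS}. For a closed set $Z\subseteq S^*M$, let $\Sh_Z(M)$ be the full subcategory of sheaves with $\msif(F)\subseteq Z$. Then $\Sh_\varnothing(M)=\Loc(M)$ is the category of locally constant sheaves. By the triangle inequality for microsupports, if one term of a fiber sequence is a local system then the other two have the same $\msif$.

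The Maslov class of a Legendrian $\Lambda\subseteq S^*M$ is the class in $H^1(\Lambda;\ZZ)$ defined by the conic Lagrangian $\RR_{>0}\Lambda$ relative to the cotangent fibers. It is invariant under Legendrian isotopy. Replacing $\alpha$ by $-\alpha$ only reverses chords, so we take all contact forms to induce the standard coorientation. We write $\Lambda_t=T_t(\Lambda)$.

\subsection{Isotopies and wrapping}

By \cite{GKS}, a contact isotopy $\psi_s$ of $S^*M$ induces autoequivalences of $\Sh(M)$. We denote them by the same letter. They satisfy $\msif(\psi_sF)=\psi_s(\msif(F))$. We call the isotopy \emph{positive} if $\alpha(\partial_s\psi_s)\geq0$. In that case there are continuation maps $\psi_sF\to\psi_{s'}F$ for $s\leq s'$. These sheaves and maps depend only on the restriction of the isotopy to a neighborhood of $\msif(F)$ \cite[Proposition 3.33]{Kuo}.

\begin{lemma}[{\cite[Lemma 2.10]{PZhou}, \cite[Proposition 3.18]{Kuo}}]\label{continuation}
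Let $F,Q\in\Sh(M)$ and let $\psi_s$, $s\in[0,1]$, be a positive isotopy. If $\msif(\psi_sF)\cap\msif(Q)=\varnothing$ for all $s>0$, then $\Hom(Q,F)\to\Hom(Q,\psi_1F)$ is an isomorphism.
\end{lemma}

For a function $g$ on $S^*M$, let $\varphi^u_g$ be the flow of the contact vector field $V$ with $\alpha(V)=g$. If $g_s$ is a non-decreasing family of functions, then $s\mapsto\varphi^1_{g_s}$ is a positive isotopy. We use the wrapping formula in the following form.

\begin{theorem}[{\cite[Theorem 1.2 and Lemma 3.31]{Kuo}; see also \cite[Section 6]{KSZ}}]\label{wrapping}
Let $Z\subseteq S^*M$ be closed. Let $g_s$, $s\geq0$, be a smooth non-decreasing family of functions with compact support in $S^*M\setminus Z$. Assume that $g_0=0$ and that $g_s\to+\infty$ uniformly on compact subsets of $S^*M\setminus Z$. Then the left and right adjoints of the inclusion $\Sh_Z(M)\subseteq\Sh(M)$ are, respectively,
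\[
F\longmapsto\operatorname*{colim}_{s\to\infty}\varphi^1_{g_s}F,\qquad\qquad
F\longmapsto\lim_{s\to\infty}\varphi^{-1}_{g_s}F .
\]
\end{theorem}

Taking $Z=\varnothing$ and $g_s=s$, we see that the left adjoint $\ell:\Sh(M)\to\Loc(M)$ of the inclusion is
\begin{equation}\label{ell}
\ell F=\operatorname*{colim}_{t\to\infty}T_tF .
\end{equation}

\subsection{Constructible sheaves}

Suppose that $M$ and the closed Legendrian $\Lambda$ are real analytic. We recall the following from \cite[Section 4]{GPS}. There is a Whitney triangulation $\sS$ of $M$ whose conormal $N^*_\infty\sS$ contains $\Lambda$. The category $\Sh_{N^*_\infty\sS}(M)$ is the category of functors from the face poset of $\sS$ to $D(k)$. The value of $F$ on a simplex $\sigma$ is its stalk there,
\[
F_\sigma=\Hom(k_{\operatorname{star}(\sigma)},F),
\]
and there is a map $F_\sigma\to F_\tau$ when $\sigma$ is a face of $\tau$. The local systems are the functors that invert all these maps. Moreover, by \cite[Theorem 4.13]{GPS}, the compact objects killed by $\ell$ form the thick subcategory generated by the corepresentatives of the microstalks at smooth Legendrian points of $N^*_\infty\sS$.

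\begin{lemma}\label{jumps}
If $F\in\Sh_\Lambda(M)$ has finite microstalks along $\Lambda$, then each map $F_\sigma\to F_\tau$ has finite cone.
\end{lemma}

\begin{proof}
The fiber of this map is $\Hom(C,F)$, where $C$ is the cone of $k_{\operatorname{star}(\tau)}\to k_{\operatorname{star}(\sigma)}$. The object $C$ is compact and has no morphisms to local systems, so $\ell C=0$. Hence $\Hom(C,F)$ lies in the thick subcategory of $D(k)$ generated by the microstalks of $F$ at smooth Legendrian points of $N^*_\infty\sS$. Each of these is zero or a microstalk along $\Lambda$.
\end{proof}

Let $G$ be constructible with finite stalks, and put $G^\vee=\sHom(G,k_M)$. By \cite[Proposition 5.4.14]{KS}, the natural map
\begin{equation}\label{tensorhom}
\Gamma(M;G^\vee\otimes F)\longrightarrow\Hom(G,F)
\end{equation}
is an isomorphism whenever $\msif(G)\cap\msif(F)=\varnothing$. Its source commutes with colimits in $F$, since $M$ is compact.

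\subsection{Microsheaves and doubling}

Let $\msh_\Lambda(\Lambda)$ be the category of microsheaves on $\Lambda$, and let
\[
m_\Lambda:\Sh_\Lambda(M)\to\msh_\Lambda(\Lambda)
\]
be the microlocalization functor. Locally on a smooth Legendrian, microsheaves are the same as local systems. The obstructions to a global identification are the Maslov class and a class in $H^2(\Lambda;k^\times)$ \cite{Guillermou,NS}. The second group vanishes for $k=\FF_2$. So if the Maslov class is zero, there is an equivalence
\begin{equation}\label{mshloc}
\msh_\Lambda(\Lambda)\simeq\Loc(\Lambda),
\end{equation}
under which the stalks of $m_\Lambda F$ are the microstalks of $F$, up to shift.

The doubling construction is due to Guillermou \cite{Guillermou} and was extended by Nadler and Shende \cite{NS}. We use the version of Kuo and Li.

\begin{theorem}[{\cite[Section 4]{KL}}]\label{doubling}
Let $\Lambda\subseteq S^*M$ be a closed real analytic Legendrian and let $T_t$ be the geodesic flow of a real analytic metric. For small $\epsilon>0$, put $\Sigma=\Lambda_{-\epsilon}\sqcup\Lambda_\epsilon$. There is a functor $w:\msh_\Lambda(\Lambda)\to\Sh_\Sigma(M)$ with the following properties.
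\begin{enumerate}
\item The functor $w$ is fully faithful.
\item Its composition with microlocalization along either $\Lambda_{-\epsilon}$ or $\Lambda_\epsilon$ is an equivalence.
\item $\Hom(wL[-1],F)\simeq\Hom(L,m_\Lambda F)$ for $L\in\msh_\Lambda(\Lambda)$ and $F\in\Sh_\Lambda(M)$.
\end{enumerate}
Moreover, for $F,F'\in\Sh_\Sigma(M)$ and small $\delta>0$, there is the Sato--Sabloff fiber sequence
\begin{equation}\label{sato}
\Hom(F',T_{-\delta}F)\longrightarrow\Hom(F',F)\longrightarrow\Hom(m_\Sigma F',m_\Sigma F).
\end{equation}
\end{theorem}

The sheaf $wL$ is glued from the cones of the maps $T_{-\epsilon}F\to T_\epsilon F$, where $F$ runs over local representatives of $L$. Thus the equivalences in (2) are the contact transformations $T_{\pm\epsilon}$, up to shift. No finiteness is required of $L$, $F$ or $F'$.

\section{Legendrians without chords}\label{quantization}

In this section we prove Theorem \ref{geometric}, and we keep its hypotheses. The absence of chords says that
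\begin{equation}\label{disjoint}
\Lambda_a\cap\Lambda_b=\varnothing\qquad\text{for all real numbers } a\neq b .
\end{equation}
By Lemma \ref{normalform}, we may assume that near $\Lambda$ the form $\alpha$ is the contact form of a real analytic metric. Theorem \ref{doubling} involves only short times and sheaves microsupported near $\Lambda$, so it then holds for the Reeb flow $T_t$ of $\alpha$.

\subsection{A sheaf with finite microstalks}

\begin{proposition}\label{microstalk}
There is a sheaf $S\in\Sh_\Lambda(M)$ whose microstalk along $\Lambda$ is finite and non-zero.
\end{proposition}

\begin{proof}
Under \eqref{mshloc}, let $L$ be the constant local system of rank one, and let $L'$ corepresent the stalk at a point of $\Lambda$. Thus $\Hom(L',L)=k$. Put
\[
Q=wL'[-1],\qquad F_0=T_{-\epsilon}(wL).
\]
Then $\msif(Q)\subseteq\Lambda_{-\epsilon}\cup\Lambda_\epsilon$ and $\msif(F_0)\subseteq\Lambda_{-2\epsilon}\cup\Lambda$. By Theorem \ref{doubling}(3), the functor $\Hom(Q,-)$ computes the microstalk on $\Sh_\Lambda(M)$.

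We first show that $\Hom(Q,F_0)$ is finite and non-zero. Apply \eqref{sato} to $F'=wL'$ and $F=wL$. The middle term is $k$ by Theorem \ref{doubling}(1), and the last term is $k\oplus k$ by Theorem \ref{doubling}(2). Therefore $\Hom(wL',T_{-\delta}wL)$ is finite and non-zero for small $\delta>0$. We have $T_{-\delta}\Sigma\cap\Sigma=\varnothing$ for $0<\delta\leq\epsilon$, so Lemma \ref{continuation} gives the same conclusion for $\delta=\epsilon$.

Next we choose a wrapping which keeps $\Lambda_{-2\epsilon}$ on its Reeb trajectory. By \eqref{disjoint}, the compact sets
\[
C_j=\bigcup_{0\leq t\leq j}\Lambda_{-2\epsilon-t},\qquad j=0,1,2,\dots,
\]
are disjoint from $\Lambda$. Choose smooth functions $0\leq\chi_0\leq\chi_1\leq\dots\leq1$ with compact support in $S^*M\setminus\Lambda$. We require that $\chi_j=1$ near $C_j$, and that every compact subset of $S^*M\setminus\Lambda$ lies in $\{\chi_j=1\}$ for large $j$. Connect $j\chi_j$ to $(j+1)\chi_{j+1}$ by the two linear segments
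\[
j\chi_j\ \leadsto\ j\chi_{j+1}\ \leadsto\ (j+1)\chi_{j+1}.
\]
After concatenating and reparametrizing, we obtain a family $g_s$ as in Theorem \ref{wrapping} for $Z=\Lambda$.

On the first segment, $g_s$ equals $j$ near $C_j$. On the second, $g_s$ equals a constant in $[j,j+1]$ near $C_{j+1}$. In either case
\[
\varphi^{-1}_{g_s}(\Lambda_{-2\epsilon})=\Lambda_{-2\epsilon-\tau(s)}\qquad\text{for some }\tau(s)\geq0,
\]
while $\varphi^{-1}_{g_s}$ is the identity near $\Lambda$. So $F_s=\varphi^{-1}_{g_s}F_0$ is microsupported in $\Lambda_{-2\epsilon-\tau(s)}\cup\Lambda$. By \eqref{disjoint}, this set never meets $\msif(Q)$. Lemma \ref{continuation} shows that all transition maps of the inverse system $\Hom(Q,F_s)$ are isomorphisms.

Let $S=\lim_sF_s$. It lies in $\Sh_\Lambda(M)$ by Theorem \ref{wrapping}. Its microstalk is
\[
\Hom(Q,S)=\lim_s\Hom(Q,F_s)\simeq\Hom(Q,F_0),
\]
which is finite and non-zero.
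\end{proof}

Since $\Lambda$ is connected, the same holds at every point of $\Lambda$. In particular $\msif(S)=\Lambda$.

\subsection{A sheaf with finite stalks}\label{finitestalks}

We now use that $M$ is simply connected. Fix a Whitney triangulation $\sS$ with $\Lambda\subseteq N^*_\infty\sS$, and regard $\sS$ as a finite poset.

\begin{lemma}\label{abelian}
Let $V$ be a functor from $\sS$ to vector spaces such that every map $V_\sigma\to V_\tau$ has finite dimensional kernel and cokernel. Then there is a map from a constant functor $U$ to $V$ such that every $U\to V_\sigma$ has finite dimensional kernel and cokernel.
\end{lemma}

\begin{proof}
Let $q$ be the projection from vector spaces to their Serre quotient by the finite dimensional ones. The functor $qV$ inverts every arrow of $\sS$, so it factors through the fundamental groupoid of $M$. It is therefore isomorphic to a constant functor, and each projection $\lim qV\to qV_\sigma$ is an isomorphism. Since $q$ is exact, it preserves finite limits. So the ordinary limit $U=\lim V$ has the required property.
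\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}(1)]
Start with the sheaf $S$ of Proposition \ref{microstalk}. By Lemma \ref{jumps}, all maps $S_\sigma\to S_\tau$ have finite cones. We modify $S$ finitely many times by taking cones and fibers with local systems. This preserves both that property and the equality $\msif(S)=\Lambda$.

The poset $\sS$ has finitely many arrows. Hence there are integers $a\leq b$ such that the cohomology sheaf $\mathcal H^j(S)$ is locally constant for $j\notin[a,b]$. The truncations $\tau^{<a}S$ and $\tau^{>b}S$ are then local systems, so we may replace $S$ by $\tau^{\geq a}\tau^{\leq b}S$.

Suppose inductively that $\tau^{<j}S$ has finite stalks, which is true for $j=a$. Lemma \ref{abelian} gives a vector space $U$ and a map $U_M\to\mathcal H^j(S)$ with stalkwise finite dimensional kernel and cokernel. The obstruction to lifting it to a map $U_M[-j]\to\tau^{\leq j}S$ is an element of
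\[
H^0\Hom\bigl(U_M[-j],\,\tau^{<j}S[1]\bigr)=\Hom_k\bigl(U,\,H^{j+1}(M;\tau^{<j}S)\bigr).
\]
The space $H^{j+1}(M;\tau^{<j}S)$ is finite dimensional. So the obstruction vanishes after we replace $U$ by a subspace of finite codimension.

Let $S'$ be the cone of the resulting map $U_M[-j]\to S$. The long exact sequence shows that $\tau^{\leq j}S'$ has finite stalks, and that $\mathcal H^i(S')=\mathcal H^i(S)$ for $i>j$. Replace $S$ by $S'$ and continue. After the step $j=b$ we have a sheaf $G$ with finite stalks and $\msif(G)=\Lambda$.
\end{proof}

\subsection{The associated local system}

\begin{proposition}\label{endomorphisms}
Let $G\in\Sh_\Lambda(M)$ have finite stalks. Then $\ell G$ is compact in $\Loc(M)$, and $\End(\ell G)\simeq\End(G)$.
\end{proposition}

\begin{proof}
For $E\in\Loc(M)$, adjunction and \eqref{tensorhom} give
\[
\Hom(\ell G,E)\simeq\Hom(G,E)\simeq\Gamma(M;G^\vee\otimes E).
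\]
The right side commutes with colimits in $E$, so $\ell G$ is compact. Now take $E=\ell G$ and use \eqref{ell}. For $t>0$ the sheaves $G$ and $T_tG$ have disjoint $\msif$, by \eqref{disjoint}. So \eqref{tensorhom} applies again, and
\[
\End(\ell G)\simeq\operatorname*{colim}_{t>0}\Gamma(M;G^\vee\otimes T_tG)\simeq\operatorname*{colim}_{t>0}\Hom(G,T_tG).
\]
By Lemma \ref{continuation}, the map $\End(G)\to\Hom(G,T_tG)$ is an isomorphism for every $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{geometric}(2)]
Let $G$ be the sheaf from part (1), and put $X=\ell G$. The complex $\End(G)$ is finite because $G$ is constructible with finite stalks on a compact manifold. By Proposition \ref{endomorphisms}, $X$ is compact and $\End(X)$ is finite.

Suppose that $X$ has finite stalk. Then the fiber $G_0$ of the unit map $G\to X$ lies in $\Sh_\Lambda(M)$, has finite stalks, and satisfies $\ell G_0=0$. Proposition \ref{endomorphisms} gives $\End(G_0)=0$, so $G_0=0$. Then $G$ is a local system, which contradicts $\msif(G)=\Lambda$.
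\end{proof}

\section{Local systems with finitely many self-extensions}\label{local}

In this section $M$ is closed and simply connected of dimension $n\geq2$, and we use homological grading. For $E\in\Loc(M)$, let $E_j$ be the homology of the stalk in degree $j$. We say that $E$ has \emph{finite rank} if its stalk is finite.

For an open set $U\subseteq M$, let $C_*(U;E)=\Gamma_c(U;E)[n]$, with homology $H_*(U;E)$. By Poincar\'e duality this is the usual, homotopy invariant, homology with local coefficients. The Poincar\'e series of a graded vector space $V$ is $[V]=\sum_j(\dim V_j)t^j$, and we abbreviate $[E_*]$ to $[E]$. Inequalities between series are meant coefficientwise. A series is \emph{bounded} if its coefficients are.

\subsection{Compact objects}

Fix $x\in M$, and let $P\in\Loc(M)$ corepresent the stalk at $x$. It is a compact generator, and it identifies $\Loc(M)$ with modules over $C_*(\Omega M)$. We have $H_*(M;P)=k$ in degree zero. The stalk homology $P_*=H_*(\Omega M)$ is finite dimensional in each degree. Put $h=[P]$.

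\begin{lemma}\label{cells}
Suppose that $E\in\Loc(M)$ is bounded below, and that $H_*(M;E)$ has a finite homogeneous basis in degrees $d_1,\dots,d_r$. Then $E$ is an iterated extension of $P[d_1],\dots,P[d_r]$, and so
\[
[E]\leq(t^{d_1}+\dots+t^{d_r})\,h .
\]
The compact objects of $\Loc(M)$ are exactly the local systems of this kind.
\end{lemma}

\begin{proof}
Suppose $E\neq0$, and let $d$ be the least degree with $E_d\neq0$. Since $M$ is simply connected, $E_d\to H_d(M;E)$ is an isomorphism. In particular $r>0$. A non-zero element of $E_d$ gives a map $P[d]\to E$ which is injective on $H_*(M;-)$. Its cone is bounded below and has homology of dimension $r-1$. The first statement follows by induction, and it shows that $E$ is compact. Conversely, the two hypotheses hold for $P$ and are preserved by shifts, cones and retracts.
\end{proof}

In particular, local systems of finite rank are compact.

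\begin{lemma}\label{duality}
\leavevmode
\begin{enumerate}
\item If $X$ is compact and $F$ has finite rank, then $\Hom(X,F)$ and $\Hom(F,X)$ are finite.
\item There is a contravariant involution $X\mapsto X'$ of the compact objects such that
\[
\Hom(X,E)\simeq C_*(M;X'\otimes E)\qquad\text{for all }E\in\Loc(M).
\]
It preserves the objects of finite rank.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), note that $F$ is a finite extension of shifts of $k_M$. The complex $\Hom(X,k_M)$ is dual to $C_*(M;X)$, and $\Hom(k_M,X)=C_*(M;X)[-n]$. Both are finite.

For (2), put $R=C_*(\Omega M)$. Reversal of loops identifies left and right $R$-modules, and under this identification $C_*(M;Y\otimes E)=Y\otimes_RE$. So the usual duality of perfect modules, $X'=\Hom_R(X,R)$, has the stated property. If $X$ has finite rank and $X^*$ is its stalkwise dual, then
\[
\Hom(X,E)=\Gamma(M;X^*\otimes E)=C_*(M;X^*\otimes E)[-n].
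\]
Hence $X'=X^*[-n]$ has finite rank.
\end{proof}

\subsection{Bounded growth}

The next lemma adapts a familiar pigeonhole argument for modules with bounded Betti numbers over a finite field; compare \cite{Alperin}.

\begin{lemma}\label{bounded}
Let $X$ be compact with $\End(X)$ finite. If $[X]$ is bounded, then $X$ has finite rank.
\end{lemma}

\begin{proof}
Consider the truncation sequence $X_{\geq j}\to X\to X_{<j}$. Its last term has finite rank. By Lemma \ref{duality}(1), $X_{\geq j}$ is a compact object with finite endomorphism complex.

Take $j$ larger than every degree in which $H_*(M;X)$ is non-zero. We have $H_i(M;X_{<j})=0$ for $i\geq j+n$, so $H_*(M;X_{\geq j})$ is concentrated in degrees $[j,j+n]$. Its dimension is at most
\[
\dim H_*(M)\cdot\sum_{i=j}^{j+n}\dim X_i ,
\]
which is bounded independently of $j$. By Lemma \ref{cells}, each $X_{\geq j}[-j]$ is an iterated extension of a bounded number of objects $P[d]$ with $0\leq d\leq n$. At each step the extension class lies in a finite dimensional vector space over the finite field $k$. So these objects fall into finitely many isomorphism classes.

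It follows that $Y=X_{\geq j}$ satisfies $Y[p]\simeq X_{\geq j+p}$ for some $j$ and some $p>0$. The composite
\[
f:Y[p]\simeq X_{\geq j+p}\longrightarrow Y
\]
is injective on stalk homology. If $Y\neq0$, then the powers of $f$ are non-zero and lie in distinct degrees, which is impossible as $\End(Y)$ is finite. Hence $Y=0$, and $X=X_{<j}$ has finite rank.
\end{proof}

\subsection{Manifolds of suspension type}

From now on $M$ is of suspension type. Choose a small open ball $B$ around $x$ and a point $x'\notin\overline B$, and put $M^\circ=M\setminus\{x'\}$. The reduced homology of $M^\circ$ is $H_i(M)$ in degrees $2\leq i\leq n-2$, and is zero in all other degrees. Define
\[
\beta(t)=\sum_{i=2}^{n-2}\dim H_i(M)\,t^{i-1},\qquad\qquad\Delta(t)=1-\beta(t)+t^{n-2}.
\]
Poincar\'e duality gives $t^{n-2}\Delta(1/t)=\Delta(t)$.

Write $M^\circ\simeq C_+Z\cup_ZC_-Z$ as a union of two cones. A local system $E$ is trivial on each cone, so excision gives
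\begin{equation}\label{wang}
H_*(M^\circ,B;E)\simeq H_*(C_+Z,Z;E)\simeq\widetilde H_{*-1}(Z)\otimes E_* .
\end{equation}
This graded space has Poincar\'e series $t\beta\,[E]$. As in the Wang sequence, the boundary map from \eqref{wang} to $H_{*-1}(B;E)=E_{*-1}$ is the action of $\widetilde H_*(Z)$ through the clutching map $Z\to\Omega M^\circ$.

Let $K(E)\subseteq E_*$ be the kernel of the boundary map of the triple $(M,M^\circ,B)$,
\[
E_{*-n}=H_*(M,M^\circ;E)\longrightarrow H_{*-1}(M^\circ,B;E).
\]

\begin{lemma}\label{recursion}
If $E$ is compact, then $\Delta\,[E]-t^{n-2}(1+t)[K(E)]$ is a Laurent polynomial. For $E=P$ it equals $1$. In particular, all but finitely many coefficients of $\Delta\,[E]$ are non-negative.
\end{lemma}

\begin{proof}
By \eqref{wang} and the exact sequence of the triple,
\[
[H_*(M,B;E)]=t\beta\,[E]-t^{n-1}\bigl([E]-[K(E)]\bigr)+t^n[K(E)].
\]
Since $H_*(M;E)$ is finite dimensional, the exact sequence of the pair $(M,B)$ shows that the left side differs from $t[E]$ by a Laurent polynomial. For $E=P$ the left side is $t(h-1)$. Divide by $t$ and rearrange.
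\end{proof}

The formula $h=1/\Delta$ is familiar from the theory of inert cell attachments \cite{Anick,HL}. We prove the version that we need.

\begin{lemma}\label{loops}
Either $h$ is bounded, or $h=1/\Delta$.
\end{lemma}

\begin{proof}
Let $A=H_*(\Omega M)$, and let $A^\circ\subseteq A$ be the image of $H_*(\Omega M^\circ)$. It is a connected Hopf subalgebra, and we write $A^\circ_+$ for its augmentation ideal. By \cite{MM}, $A$ is free as a left $A^\circ$-module:
\[
A\cong A^\circ\otimes W,\qquad W=A/A^\circ_+A .
\]
Let $I=\{a\in A^\circ: A^\circ_+a=0\}$ be the space of left integrals of $A^\circ$. The subspace of $A$ killed by $A_+^\circ$ is then $I\otimes W$.

The space $K(P)$ is the image of $H_*(M,B;P)\to H_*(M,M^\circ;P)$. Up to a shift, this is the restriction map from $\Gamma(M\setminus B;P)$ to the stalk of $P$ at $x'$. A class in its source is a map from a shifted constant sheaf on $M\setminus B$ to $P$. Its value at $x'$ is therefore killed by $H_{>0}(\Omega(M\setminus B))$. There is a diffeomorphism of $M$ exchanging $x$ and $x'$, so we conclude that
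\begin{equation}\label{socle}
[K(P)]\leq[I]\,[W].
\end{equation}

The space of left integrals of a Hopf algebra is zero if the algebra is infinite dimensional, and is one dimensional otherwise \cite[Chapter V]{Sweedler}. If $A^\circ$ is infinite dimensional, then $K(P)=0$ by \eqref{socle}, and Lemma \ref{recursion} gives $h=1/\Delta$.

Suppose that $A^\circ$ is finite dimensional, so that $[I]=t^s$ for some $s\geq0$. For $j\geq1$ consider the exact sequence
\[
H_{j+1}(M^\circ,B;P)\longrightarrow H_{j+1}(M,B;P)\cong A_j\longrightarrow K(P)_{j+1-n}\longrightarrow0 .
\]
By the description of the boundary map after \eqref{wang}, the image of the first arrow lies in $A^\circ_+A$. Together with \eqref{socle}, this gives
\[
\dim W_j\leq\dim K(P)_{j+1-n}\leq\dim W_{j-(n-1+s)}\qquad(j\geq1).
\]
Hence $[W]$ is bounded, and so is $h=[A^\circ][W]$.
\end{proof}

Suppose now that $h$ is unbounded, and let $\rho$ be its radius of convergence. Then $h=1/\Delta$ and $0<\rho\leq1$. By Pringsheim's theorem $\Delta(\rho)=0$, and $\Delta>0$ on $[0,\rho)$.

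\begin{lemma}\label{growth}
Assume that $h$ is unbounded, and let $X$ be compact. Then either $[X]$ is bounded, or there is $c>0$ such that $[X](t)\geq c/\Delta(t)$ for all $t<\rho$ close to $\rho$.
\end{lemma}

\begin{proof}
We begin with a property of $\Delta$. Since $\beta(1)\geq\beta(\rho)=1+\rho^{n-2}>1$, we have $\beta(1)\geq2$. Thus $n\geq4$ and $\Delta(1)\leq0$. Factor
\[
\Delta(t)=(1-t/\rho)\,\Delta_1(t),\qquad\Delta_1(t)=\sum_{j=0}^{n-3}a_jt^j,
\]
and put $\sigma_j=a_0+\dots+a_j$ for all $j\geq0$, with $a_j=0$ for $j>n-3$. We claim that
\begin{equation}\label{partial}
\sigma_0=1\qquad\text{and}\qquad\sigma_j\geq0\ \text{ for all } j .
\end{equation}

The number $a_j\rho^j$ is the sum of the terms of degree at most $j$ in $\Delta(\rho)$. It equals $1$ for $j=0$ and is non-increasing for $0\leq j\leq n-3$. So the $a_j$ are positive up to some index and non-positive after it. Consequently $\sigma_j$ first increases and then decreases to $\Delta_1(1)$, and it suffices to check that $\Delta_1(1)\geq0$. If $\rho<1$, then $\Delta_1(1)=\Delta(1)/(1-1/\rho)\geq0$. If $\rho=1$, differentiating the identity $t^{n-2}\Delta(1/t)=\Delta(t)$ at $t=1$ shows that $1$ is a double root of $\Delta$, so $\Delta_1(1)=0$. This proves \eqref{partial}.

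Shift $X$ so that $[X]$ is a power series, and write $\Delta\,[X]=\sum_jf_jt^j$. By Lemma \ref{cells}, this series converges on $[0,\rho)$, and its values there are non-negative. By Lemma \ref{recursion}, there is $j_0$ with $f_j\geq0$ for $j\geq j_0$. Monotone convergence gives
\[
\lim_{t\uparrow\rho}\Delta(t)[X](t)=\sum_jf_j\rho^j\in[0,\infty].
\]
If this limit is positive, the second alternative holds.

Suppose that it is zero. Then $\sum_{i\leq j}f_i\rho^i\leq0$ for all $j\geq j_0$. The coefficients of the series $\Delta_1[X]=\Delta\,[X]/(1-t/\rho)$ are
\[
b_j=\rho^{-j}\sum_{i\leq j}f_i\rho^i ,
\]
so $b_j\leq0$ for $j\geq j_0$. By \eqref{partial}, for every $J\geq j_0$ we get
\[
\dim X_J\leq\sum_{i\leq J}\sigma_{J-i}\dim X_i=\sum_{j\leq J}b_j\leq\sum_{j<j_0}b_j .
\]
Thus $[X]$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{algebraic}]
Suppose that $X$ is compact, that $\End(X)$ is finite, and that $X$ does not have finite rank. By Lemma \ref{duality}(2), the same is true of $X'$. Lemma \ref{bounded} shows that $[X]$ and $[X']$ are both unbounded. Then $h$ is unbounded by Lemma \ref{cells}. By Lemma \ref{growth}, there is $c>0$ such that
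\[
[X'\otimes X](t)=[X'](t)\,[X](t)\geq\frac{c}{\Delta(t)^2}
\]
for $t<\rho$ close to $\rho$.

On the other hand, $X'\otimes X$ is bounded below, and $C_*(M;X'\otimes X)\simeq\End(X)$ is finite. Lemma \ref{cells} gives a constant $C$ with
\[
[X'\otimes X](t)\leq C\,h(t)=\frac{C}{\Delta(t)}
\]
for the same $t$. These two bounds are incompatible, since $\Delta(t)\to0$ as $t\uparrow\rho$.
\end{proof}

\section{Proof of the main theorem}\label{final}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{submersion}, we may assume that $M$ itself is of suspension type. Suppose that $\Lambda$ has vanishing Maslov class and no chord. After passing to a component, we may assume that $\Lambda$ is connected.

Give $M$ a real analytic structure. The Legendrian $\Lambda$ can be approximated by real analytic Legendrians \cite[Corollary 6.25]{CE}. Hence some contactomorphism $\psi$ isotopic to the identity takes $\Lambda$ to a real analytic Legendrian. This Legendrian has vanishing Maslov class and has no chord for $\psi_*\alpha$. Theorem \ref{geometric}(2) now produces a local system which Theorem \ref{algebraic} forbids.
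\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
(1) The complement $M^\circ$ of a point is $(r-1)$-connected. By Poincar\'e duality, $H^i(M^\circ;\ZZ)=0$ for positive $i>n-r$. So $M^\circ$ has the homotopy type of a complex whose cells, apart from the base point, have dimensions between $r$ and $n-r\leq2r-1$. By the Freudenthal theorem, such a complex is a suspension.

(2) The universal cover is a closed manifold to which (1) applies with $r=2$, and the covering map is a submersion.

(3) We have $(S^a\times S^b)^\circ\simeq S^a\vee S^b$ and $(M_1\#M_2)^\circ\simeq M_1^\circ\vee M_2^\circ$. A wedge of suspensions is a suspension.

(4) Let $M\subseteq\CP^q$ have complex dimension $r\geq2$, and let $N\subseteq S^{2q+1}$ be its preimage under the Hopf map. By the Lefschetz theorem the pair $(\CP^q,M)$ is $r$-connected, and hence so is $(S^{2q+1},N)$. Thus $N$ is $(r-1)$-connected of dimension $2r+1\leq3r-1$. It is of suspension type by the proof of (1), and it is a circle bundle over $M$.

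(5) Let $N\to M$ be the principal torus bundle whose Chern classes form a basis of $H^2(M;\ZZ)$. Then $N$ is $2$-connected of dimension at most $8$, so the proof of (1) applies to $N$ with $r=3$.
\end{proof}

\appendix
\section{Appendix}

We record the two elementary facts from contact geometry used above.

\subsection{Contact forms near a Legendrian}

\begin{lemma}\label{normalform}
Let $\alpha_0$ and $\alpha_1$ define the same cooriented contact structure $\xi$, and let $\Lambda$ be a closed Legendrian. There is a contactomorphism $\psi$ which fixes $\Lambda$ pointwise and satisfies $\psi^*\alpha_1=\alpha_0$ near $\Lambda$.
\end{lemma}

\begin{proof}
Write $\alpha_s=(1-s)\alpha_0+s\alpha_1=f_s\alpha_0$, and let $R_s$ be its Reeb field. In a standard neighborhood $J^1\Lambda$, the hypersurface $\{z=0\}$ is tangent to $\xi$ along $\Lambda$. It is therefore transverse to every $R_s$ near $\Lambda$. Near $\Lambda$, solve
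\[
dg_s(R_s)=-\dot f_s/f_s,\qquad g_s|_{\{z=0\}}=0,
\]
and extend $g_s$ by a cutoff. Let $V_s$ be the contact vector field with $\alpha_s(V_s)=g_s$. It vanishes along $\Lambda$, since $g_s$ and $dg_s|_\xi$ do. Near $\Lambda$ we have $\mathcal L_{V_s}\alpha_s=dg_s(R_s)\alpha_s=-\dot\alpha_s$. So the time one map of $V_s$ is the required $\psi$.
\end{proof}

\subsection{Submersions}

\begin{lemma}\label{submersion}
Let $p:N\to M$ be a submersion of closed connected manifolds. Suppose that $S^*M$ contains a non-empty closed Legendrian with vanishing Maslov class and without chords for some contact form. Then so does $S^*N$.
\end{lemma}

\begin{proof}
Write $\dot T^*M$ for the complement of the zero section. The Reeb flow on $S^*M$ is induced by the Hamiltonian flow of a positive function $H$ on $\dot T^*M$ which is homogeneous of degree one. Consider
\[
\mathcal C=\{(y,dp_y^*\eta):y\in N,\ \eta\in\dot T^*_{p(y)}M\}\subseteq\dot T^*N .
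\]
This is a closed conic coisotropic submanifold. The projection $q:\mathcal C\to\dot T^*M$ pulls the symplectic form back to that of $\mathcal C$, and $\ker dq$ is the characteristic distribution.

Extend $H\circ q$ to a positive function $\widehat H$ on $\dot T^*N$, homogeneous of degree one. Since $d\widehat H$ vanishes on $\ker dq$, the Hamiltonian field of $\widehat H$ is tangent to $\mathcal C$ and projects to that of $H$. If $\Lambda\subseteq S^*M$ is a closed Legendrian, then $q^{-1}(\RR_{>0}\Lambda)$ is the cone over a closed Legendrian $\widehat\Lambda\subseteq S^*N$. Every chord of $\widehat\Lambda$ projects to a chord of $\Lambda$ of the same length.

Finally, the tangent spaces of the cone over $\widehat\Lambda$ are contained in $T\mathcal C$, and the cotangent fibers of $N$ are transverse to $\mathcal C$. Linear symplectic reduction along $T\mathcal C$ therefore preserves their relative Maslov class. The two reductions are the tangent spaces of $\RR_{>0}\Lambda$ and of the cotangent fibers of $M$. So the Maslov class of $\widehat\Lambda$ is the pullback of that of $\Lambda$.
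\end{proof}

\begin{thebibliography}{99}

\bibitem{Alperin} J.~L. Alperin, \emph{Periodicity in groups}, Illinois J. Math. 21 (1977).

\bibitem{Anick} D.~Anick, \emph{Non-commutative graded algebras and their Hilbert series}, J. Algebra 78 (1982).

\bibitem{Arnold} V.~I. Arnol'd, \emph{First steps in symplectic topology}, Russian Math. Surveys 41 (1986).

\bibitem{AR} M.~Auslander and I.~Reiten, \emph{On a generalized version of the Nakayama conjecture}, Proc. Amer. Math. Soc. 52 (1975).

\bibitem{BC} F.~Bro\'ci\'c and D.~Cant, \emph{Lengths of Reeb chords and Viterbo restriction}, arXiv:2606.16270.

\bibitem{BCS} F.~Bro\'ci\'c, D.~Cant and E.~Shelukhin, \emph{The chord conjecture for conormal bundles}, arXiv preprint, 2024.

\bibitem{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem{GPS} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).

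\bibitem{Guillermou} S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).

\bibitem{GKS} S.~Guillermou, M.~Kashiwara and P.~Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

\bibitem{GZ} K.~Guo and Z.~Zhou, \emph{The Arnol'd chord conjecture for $ST^*T^3$}, arXiv:2606.15318.

\bibitem{HL} S.~Halperin and J.-M. Lemaire, \emph{Suites inertes dans les alg\`ebres de Lie gradu\'ees}, Math. Scand. 61 (1987).

\bibitem{HSW} M.~Hu, V.~Shende and D.~Wang, \emph{A proper dg algebra which does not cogenerate}, arXiv:2609.34193.

\bibitem{HSV} C.~Huneke, L.~\c{S}ega and A.~Vraciu, \emph{Vanishing of Ext and Tor over some Cohen--Macaulay local rings}, Illinois J. Math. 48 (2004).

\bibitem{HT} M.~Hutchings and C.~H. Taubes, \emph{Proof of the Arnold chord conjecture in three dimensions}, I, Math. Res. Lett. 18 (2011); II, Geom. Topol. 17 (2013).

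\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem{Kuo} C.~Kuo, \emph{Wrapped sheaves}, Adv. Math. 415 (2023), arXiv:2102.06791.

\bibitem{KL} C.~Kuo and W.~Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.

\bibitem{KSZ} C.~Kuo, V.~Shende and B.~Zhang, \emph{On the Hochschild cohomology of Tamarkin categories}, arXiv:2312.11447.

\bibitem{MM} J.~Milnor and J.~Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

\bibitem{Mohnke} K.~Mohnke, \emph{Holomorphic disks and the chord conjecture}, Ann. of Math. 154 (2001).

\bibitem{NS} D.~Nadler and V.~Shende, \emph{Sheaf quantization in Weinstein symplectic manifolds}, arXiv:2007.10154.

\bibitem{Shelukhin} E.~Shelukhin, \emph{On orderability and the chord conjecture}, arXiv:2608.10493.

\bibitem{Sweedler} M.~Sweedler, \emph{Hopf algebras}, W.~A. Benjamin, 1969.

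\bibitem{PZhou} P.~Zhou, \emph{Sheaf quantization of Legendrian isotopy}, Compos. Math. 159 (2023).

\bibitem{ZZhou} Z.~Zhou, \emph{On the minimal symplectic area of Lagrangians}, J. Symplectic Geom. 20 (2022).

\end{thebibliography}
\end{document}
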